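\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks=true}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title{Hyper-K\"ahler fibers of Calabi--Yau manifolds}
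\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Leung asked whether Calabi--Yau manifolds can be fibered in hyper-K\"ahler manifolds, and Zhang--Zuo found restrictions in the semistable case. We treat arbitrary fibrations over a smooth base. If the fibers have dimension $2k$, we prove that the multiplicities of the components of a codimension one fiber are prime to $k$ and congruent to each other modulo $k$, and that they determine the canonical class of the base modulo $k$. Together with a construction, this shows that a Calabi--Yau manifold fibered over $\P^n$ in hyper-K\"ahler fourfolds exists if and only if $n$ is odd.

Over $\P^n$ we prove that $k$ divides $n+1$ and that there are no multiple fibers in codimension one, apart from three numerical cases over the projective line. This requires a condition on the multiplicities, which holds for $k=2$, in Picard number two, and in the presence of a rational section. In particular, a hyper-K\"ahler divisor in a Calabi--Yau manifold of Picard number two has dimension $2$, $4$, $6$ or $10$.
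\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Many Calabi--Yau threefolds are fibered in K3 surfaces. In higher dimension a K3 surface has two analogs, Calabi--Yau manifolds and hyper-K\"ahler manifolds. The first kind occurs as a fiber in every dimension, as one sees from hypersurfaces in products of projective spaces. In this paper we show that the second kind is subject to strong arithmetic restrictions.

The question whether a Calabi--Yau manifold can be fibered in higher-dimensional hyper-K\"ahler manifolds is due to Leung. It is recorded by Zhang and Zuo \cite[\S 3]{ZhangZuo}, who studied it for semistable fibrations. They showed that the fibers are then fourfolds if the base is $\P^1$, and they bounded the dimension of the fibers by a constant depending on the base \cite[Theorem 3.2]{ZhangZuo}. More recently, Calabi--Yau varieties of fixed dimension with symplectic fibers of a fixed deformation type were shown to be birationally bounded \cite{EFGMS}.

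Semistability is a real restriction here, since it cannot be arranged by a base change without losing the triviality of the canonical bundle. Our first result makes no assumption on the singular fibers.

\begin{theorem}[see Theorem \ref{thm:congruence}]\label{thm:congruence-intro}
Let $X$ be a smooth projective K-trivial variety, and let $f\colon X \to B$ be a fibration over a smooth projective variety whose general fiber is a hyper-K\"ahler manifold of dimension $2k \ge 4$. For every prime divisor $D \subset B$, the multiplicities of the components of $f^*D$ dominating $D$ all have the same class $b_D \in \Z/k$. This class is invertible, and
\[
K_B = \sum_D \,(b_D^{-1} - 1)\, D \qquad \text{in } \Pic(B) \otimes \Z/k.
\]
\end{theorem}

For example, if the fibers are fourfolds, then all these multiplicities are odd and $K_B$ is divisible by $2$. The theorem also gives an explicit form of the bound of Zhang and Zuo, with semistability replaced by a much weaker condition.

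\begin{corollary}\label{cor:bound}
In Theorem \ref{thm:congruence-intro}, assume that $X$ is a Calabi--Yau manifold and that every $f^*D$ has a reduced component dominating $D$. Then $K_B$ is divisible by $k$ and $k \le \dim B + 1$. If equality holds, then $B$ is a projective space.
\end{corollary}

For $k=2$ and $k=3$ the divisibility is the only obstruction over a projective space. In particular Leung's question has a positive answer, and the bound in Corollary \ref{cor:bound} is attained over $\P^1$ and $\P^2$.

\begin{theorem}[see Proposition \ref{prop:examples}]\label{thm:existence-intro}
If $k \in \{2,3\}$ divides $n+1$, then there is a Calabi--Yau manifold fibered over $\P^n$ in hyper-K\"ahler manifolds of dimension $2k$. Consequently, a Calabi--Yau manifold fibered over $\P^n$ in hyper-K\"ahler fourfolds exists if and only if $n$ is odd.
\end{theorem}

\medskip

We next ask when multiple fibers can destroy the divisibility. Let $m_D$ be the largest integer dividing the divisor $f^*D$. We call $f$ \emph{tame} if $m_D \equiv b_D \pmod k$ for all $D$. This holds if $f$ is semistable, if $f$ has a rational section, if $\rho(X) = \rho(B)+1$, and always when $k=2$; see Lemma \ref{lem:tame}.

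\begin{theorem}[see Theorem \ref{thm:Pn}]\label{thm:Pn-intro}
Let $X$ be a simply-connected smooth projective K-trivial variety, and let $f\colon X \to \P^n$ be a tame fibration in hyper-K\"ahler manifolds of dimension $2k \ge 4$. Then either $f$ has no codimension one multiple fibers and $k$ divides $n+1$, or $n=1$ and one of the following holds:
\begin{enumerate}
\item $k=2$, and there is one multiple fiber, of multiplicity $3$;
\item $k=3$, and there is one multiple fiber, of multiplicity $2$;
\item $k=5$, and there are two multiple fibers, of multiplicities $2$ and $3$.
\end{enumerate}
\end{theorem}

The fibration need not be flat. For K3 fibers, and more generally for Calabi--Yau fibers, the multiple fibers were determined by Kim, Oguiso and Shinder \cite[Theorem 1.3]{KOS}. The only possibility in that case is a single double fiber over $\P^1$, and it occurs by \cite{BorisovNuer}.

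A smooth K-trivial divisor in a Calabi--Yau manifold is a fiber of a morphism to $\P^1$, so we obtain a statement in which no fibration appears.

\begin{corollary}\label{cor:divisor}
A hyper-K\"ahler manifold which is a divisor in a Calabi--Yau manifold of Picard number two has dimension $2$, $4$, $6$ or $10$.
\end{corollary}

For a pencil that is not assumed to be tame we prove a weaker result, Proposition \ref{prop:pencil}. If $k \ge 3$, then $b_p = 1$ away from two points $p_1, p_2 \in \P^1$, and $b_{p_1} + b_{p_2} = 0$.

Three questions remain open. We do not know whether a non-tame fibration exists. This is related to the difference between the least multiplicity of a fiber and the greatest common divisor of its multiplicities \cite{Campana}, which can be large for Calabi--Yau fibers \cite{Javanpeykar}. We do not know whether the three exceptional cases of Theorem \ref{thm:Pn-intro} occur, although their multiple fibers exist locally (Example \ref{ex:Enriques}). Finally, we have no Calabi--Yau examples with $k \ge 4$.

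\medskip

Let us outline the proofs. In \S\ref{sec:multiplicities} we compare the pole order of a relative symplectic form $\sigma$ along a fiber component with the pole order of $\sigma^k$. Linear algebra gives one inequality. The opposite one follows from the Fujiki relation and H\"older's inequality, because the volume form of $X$ is square integrable. The resulting equality is Theorem \ref{thm:congruence-intro}.

For Theorem \ref{thm:Pn-intro} we use the method of \cite{KOS}. A multiple fiber gives a root $L$ of $f^*\cO(1)$, the higher direct images of the powers of $L$ are locally free by theorems of Koll\'ar, and the fact that $\chi(X,L^j)$ is a polynomial in $j$ becomes an obstruction. With hyper-K\"ahler fibers there are $k+1$ nonzero direct images. In \S\ref{sec:direct-images} we identify all of them with shifts of the first one, using a class constructed from the Poisson tensor $\sigma^{-1}$. In \S\ref{sec:Pn} we deduce that a multiple fiber over $\P^n$ with $n \ge 2$ would give a double root of $1+x+\dots+x^k$. The examples are constructed in \S\ref{sec:examples}.

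\medskip

\noindent{\bf Conventions and Notation.}
All varieties are complex. A smooth variety is \emph{K-trivial} if its canonical bundle is trivial. A \emph{Calabi--Yau manifold} is a simply-connected smooth projective K-trivial variety $X$ with $\rH^i(X,\cO_X)=0$ for $0<i<\dim X$. A \emph{hyper-K\"ahler manifold} is a simply-connected compact K\"ahler manifold $F$ such that $\rH^0(F,\Omega^2_F)$ is spanned by a symplectic form. If $\dim F = 2k$, then $\rH^*(F,\cO_F) \simeq \CC[x]/(x^{k+1})$ with $\deg x = 2$ \cite{Beauville}. A \emph{fibration} is a surjective projective morphism with connected fibers onto a normal variety of positive dimension.

Given a prime divisor $D \subset B$, a \emph{component over $D$} is an irreducible component of $f^*D$ which dominates $D$. We write
\[
f^*D = m_D\, G_D,
\]
where $G_D$ is an integral divisor and $m_D$ is as large as possible. We say that $f$ has a \emph{codimension one multiple fiber} if some $m_D$ is greater than $1$.

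\begin{assumption}\label{as:main}
The variety $X$ is smooth, projective and K-trivial, $B$ is smooth and projective of dimension $n \ge 1$, and $f\colon X \to B$ is a fibration whose general fiber $F$ is a hyper-K\"ahler manifold of dimension $2k$, with $k \ge 2$.
\end{assumption}

\section{Multiplicities of the singular fibers}\label{sec:multiplicities}

We work under Assumption \ref{as:main} and fix a nowhere vanishing top form $\Omega$ on $X$. Over the open set where $f$ is smooth, all fibers are hyper-K\"ahler and $f_*\Omega^2_{X/B}$ is a line bundle. Fix a nonzero rational section $\sigma$ of it.

For a rational $n$-form $\gamma$ on $B$, the product $\sigma^i \wedge f^*\gamma$ is a well-defined rational $(2i+n)$-form on $X$. There is a unique rational $n$-form $\beta$ on $B$ with
\begin{equation}\label{eq:beta}
\sigma^k \wedge f^*\beta = \Omega.
\end{equation}
We put $w_D = \ord_D \beta$, so that
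\begin{equation}\label{eq:KB}
K_B = \sum_D w_D D.
\end{equation}

Let $E$ be a component over $D$, of multiplicity $b$. Near a general point of $E$ and its image there are analytic coordinates $(x,z,y)$ on $X$ and $(t,z)$ on $B$, with $z=(z_2,\dots,z_n)$ and $y=(y_1,\dots,y_{2k})$, such that
\begin{equation}\label{eq:chart}
E = \{x=0\}, \qquad D = \{t=0\}, \qquad f(x,z,y) = (x^b,z).
\end{equation}
In this chart $\sigma = \sum_{i<j} \sigma_{ij}\, dy_i \wedge dy_j$ with meromorphic coefficients. Let $p_E \in \Z$ be the largest pole order along $E$ of the functions $\sigma_{ij}$.

\begin{proposition}\label{prop:pole}
We have
\begin{equation}\label{eq:pole}
k\, p_E = b\,(w_D+1) - 1.
\end{equation}
Moreover, the form $x^{p_E}\sigma$ in the variables $y$ is nondegenerate at a general point of $E$.
\end{proposition}

\begin{proof}
Write $w = w_D$ and $p = p_E$. Up to a unit, $f^*\beta$ equals $x^{b(w+1)-1}\,dx \wedge dz$. By \eqref{eq:beta}, the pole order of $\sigma^k$ along $E$ is therefore $b(w+1)-1$. This order is at most $kp$, with equality exactly when $x^p\sigma$ is generically nondegenerate along $E$. Since all the numbers are integers, both statements will follow from the strict inequality
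\begin{equation}\label{eq:strict}
kp < b(w+1).
\end{equation}

Let $\Delta \subset B$ be a small polydisc with coordinates $(t,z)$, centered at a general point of $D$. We may assume that $f$ is smooth over $\Delta \setminus D$, that $\sigma$ has no zeros or poles there, and that $\beta$ is a unit times $t^w\, dt \wedge dz$ near the closure of $\Delta$. Choose a K\"ahler form $h$ on $X$. For $u \in \Delta \setminus D$ with fiber $F_u$ put
\[
N(u) = \int_{F_u} \sigma \wedge \bar\sigma \wedge h^{2k-2}, \qquad
V(u) = \int_{F_u} (\sigma \wedge \bar\sigma)^k.
\]
The first integrand is a positive constant times $|\sigma|_h^2$ times the volume form of $F_u$.

The Fujiki relation \cite{Fujiki} says that $\int_{F_u} \alpha^{2k} = c\, q(\alpha)^k$ on $\rH^2(F_u,\CC)$, where $c>0$ and $q$ is the Beauville--Bogomolov--Fujiki form. We have $q(\sigma) = q(\sigma,h) = 0$. Applying the relation to linear combinations of $\sigma$, $\bar\sigma$ and $h$ and comparing coefficients gives
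\[
N(u)^k = c_k\, V(u) \left( \int_{F_u} h^{2k} \right)^{k-1}
\]
with $c_k>0$ depending only on $k$. The last integral does not depend on $u$. Hence $N^k$ is a constant multiple of $V$.

Let $d\lambda$ denote Lebesgue measure and put $d\mu = |t|^{-2}\, d\lambda(t,z)$. Since $f$ is proper, the function $|t|^{-2\varepsilon}$ is integrable on $f^{-1}(\Delta)$ for some $\varepsilon>0$. Integrate it against the volume form defined by $\Omega$. By \eqref{eq:beta} and Fubini's theorem we get
\[
\int_\Delta |t|^{2(w+1)-2\varepsilon}\, N^k\, d\mu < \infty.
\]
H\"older's inequality now gives
\[
\int_\Delta |t|^{\frac{2(w+1)}{k}} N\, d\mu
\le \left( \int_\Delta |t|^{2(w+1)-2\varepsilon} N^k\, d\mu \right)^{\frac1k}
\left( \int_\Delta |t|^{\frac{2\varepsilon}{k-1}}\, d\mu \right)^{\frac{k-1}{k}} < \infty.
\]
The left-hand side is the integral of a nonnegative density over $f^{-1}(\Delta)$. Restricting it to a small chart \eqref{eq:chart}, we find
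\[
\int |x|^{\frac{2b(w+1)}{k} - 2} \sum_{i<j} |\sigma_{ij}|^2 \; d\lambda(x,z,y) < \infty.
\]
Some $\sigma_{ij}$ has pole order $p$ along $\{x=0\}$, so $b(w+1)/k - p > 0$. This is \eqref{eq:strict}.
\end{proof}

\begin{theorem}\label{thm:congruence}
Under Assumption \ref{as:main}, the multiplicities of the components over a prime divisor $D \subset B$ have a common class $b_D \in (\Z/k)^\times$, and $K_B = \sum_D (b_D^{-1}-1)D$ in $\Pic(B) \otimes \Z/k$.
\end{theorem}

\begin{proof}
By \eqref{eq:pole}, each such multiplicity is inverse to $w_D+1$ modulo $k$. Thus $b_D$ is well defined and invertible, and $w_D \equiv b_D^{-1}-1$. The formula follows from \eqref{eq:KB}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bound}]
All $b_D$ are equal to $1$, so $K_B$ is divisible by $k$. The base of a fibration of a Calabi--Yau manifold with positive-dimensional fibers is rationally connected; see \cite{KollarLarsen} and \cite[Corollary 5.1]{BDCS}. Hence $B$ contains a rational curve $C$ with $0 < -K_B \cdot C \le n+1$ \cite[IV.2]{Kollar-curves}, and $k \le n+1$.

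Suppose that $k=n+1$. Every rational curve through a very general point of $B$ is free, so its anticanonical degree is a positive multiple of $n+1$. A uniruled projective manifold of dimension $n$ on which all such curves have anticanonical degree at least $n+1$ is $\P^n$ \cite[Corollary 0.4]{CMSB}.
\end{proof}

\begin{definition}\label{def:tame}
The fibration $f$ is \emph{tame} if $m_D \equiv b_D \pmod k$ for every prime divisor $D \subset B$.
\end{definition}

\begin{lemma}\label{lem:tame}
The fibration $f$ is tame in each of the following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $k=2$;
\item there is a reduced component over every $D$, as happens when $f$ is semistable or has a rational section;
\item $\rho(X) = \rho(B)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), the multiplicities of the components over $D$ are odd by Theorem \ref{thm:congruence}, hence so is their common divisor $m_D$.

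In case (ii) we have $m_D=1$ and $b_D=1$. A rational section is defined at the generic point of $D$ and pulls $f^*D$ back to $D$, so it meets a reduced component over $D$.

In case (iii), the space $N^1(X)_\QQ$ is spanned by $f^*N^1(B)_\QQ$ and an ample class. A component $E$ over $D$ is trivial on $F$, so it is numerically a pullback and has degree zero on every curve in a fiber. As the fibers are connected, $E$ contains each fiber that it meets. Thus $f^*D$ is a multiple of $E$, and $m_D$ is the multiplicity of $E$.
\end{proof}

\section{Direct images of vertical line bundles}\label{sec:direct-images}

In this section $f$ satisfies Assumption \ref{as:main} and is tame. We call a line bundle on $X$ \emph{vertical} if it has the form
\[
M = \cO_X\Big( \sum_D e_D G_D \Big)
\]
for integers $e_D$, almost all zero. A local section of $f_*M$ is a rational function on $X$ which is constant on the general fiber, and so comes from $B$. Since $G_D = f^*D/m_D$, this gives
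\begin{equation}\label{eq:floor}
f_*M = \cO_B\Big( \sum_D \lfloor e_D/m_D \rfloor\, D \Big).
\end{equation}

We will use the following consequence of the theorems of Koll\'ar \cite{KollarI, KollarII}.

\begin{proposition}[{\cite[Proposition 2.3]{KOS}}]\label{prop:locally-free}
Let $f\colon X \to B$ be a surjective morphism of smooth projective varieties with $X$ K-trivial, and let $M$ be a line bundle on $X$. If a positive power of $M$ is pulled back from $B$, then all the sheaves $\rR^if_*M$ are locally free.
\end{proposition}

A vertical line bundle $M$ satisfies this hypothesis and is trivial on $F$. Therefore $\rR^if_*M$ is a line bundle for $i = 0,2,\dots,2k$, and is zero otherwise. Grothendieck duality gives
\begin{equation}\label{eq:duality}
\rR^{2k}f_*M \simeq (f_*M^{-1})^\vee \otimes \omega_B.
\end{equation}

By tameness, $m_D(w_D+1) \equiv 1 \pmod k$. We can thus define an integral divisor
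\begin{equation}\label{eq:P}
P = \sum_D \frac{m_D(w_D+1)-1}{k}\; G_D.
\end{equation}
The sum is finite, because $m_D=1$ and $w_D=0$ for almost all $D$.

\begin{theorem}\label{thm:direct-images}
For every vertical line bundle $M$ and every $0 \le i \le k$ there is an isomorphism
\[
\rR^{2i}f_*M \simeq f_*\big( M(iP) \big).
\]
\end{theorem}

\begin{proof}
Only finitely many prime divisors of $X$ have an image of codimension at least two. Let $B^\circ$ be the complement of these images, and put $X^\circ = f^{-1}(B^\circ)$.

Inverting $\sigma$ on the smooth fibers gives a rational section $\pi$ of $\wedge^2T_X$, which is regular along every divisor dominating $B$. Let $E$ be a component over $D$, of multiplicity $b$. By Proposition \ref{prop:pole}, the order of $\pi$ along $E$ is $p_E$, and
\[
p_E - \ord_E P = \frac{b(w_D+1)-1}{k} - \frac{b}{m_D} \cdot \frac{m_D(w_D+1)-1}{k} = \frac{b/m_D-1}{k} \ge 0.
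\]
Hence $\pi$ is a regular section of $\wedge^2T_X(-P)$ over $X^\circ$. Contracting it with the square of an ample class $h \in \rH^1(X,\Omega^1_X)$, we obtain a class
\[
\tau \in \rH^2\big( X^\circ, \cO_X(-P) \big).
\]
On a general fiber $F$, the product $\sigma^k \wedge \tau$ is a nonzero multiple of $\sigma^{k-1} \wedge h^2$. The latter class is nonzero, because $\int_F (\sigma \wedge \bar\sigma)^{k-1} \wedge h^2 > 0$. Thus $\tau|_F$ generates the algebra $\rH^*(F,\cO_F)$, and $\tau^k|_F \ne 0$.

Cup product with $\tau$ defines nonzero maps of line bundles
\begin{equation}\label{eq:chain}
f_*M \longrightarrow \rR^2f_*\big(M(-P)\big) \longrightarrow \cdots \longrightarrow \rR^{2k}f_*\big(M(-kP)\big)
\end{equation}
on $B^\circ$. They extend to $B$, since $B \setminus B^\circ$ has codimension at least two.

We claim that the two ends of \eqref{eq:chain} are isomorphic. Write $M = \cO_X(\sum e_DG_D)$. We have
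\[
\left\lfloor \frac{m_D(w_D+1)-1-e_D}{m_D} \right\rfloor = w_D - \left\lfloor \frac{e_D}{m_D} \right\rfloor.
\]
By \eqref{eq:floor} and \eqref{eq:KB}, this means that $f_*(M^{-1}(kP)) \simeq \omega_B \otimes (f_*M)^\vee$. The claim now follows from \eqref{eq:duality}.

A nonzero map between isomorphic line bundles on a projective variety has no zeros. Hence the composition \eqref{eq:chain} has no zeros, and each of its factors is an isomorphism. Replacing $M$ by $M(iP)$ gives the theorem.
\end{proof}

\section{Fibrations over projective space}\label{sec:Pn}

\subsection{Tame fibrations}

We now compute Euler characteristics with Theorem \ref{thm:direct-images}.

\begin{theorem}\label{thm:Pn}
In Assumption \ref{as:main}, suppose that $X$ is simply-connected, that $B = \P^n$, and that $f$ is tame.
\begin{enumerate}
\item If $f$ has no codimension one multiple fibers, then $k$ divides $n+1$.
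\item If $f$ has a codimension one multiple fiber, then $n=1$. In this case $k$ and the multiplicities of the multiple fibers are
\[
(k;m_1) = (2;3), \qquad (k;m_1) = (3;2), \qquad \text{or} \qquad (k;m_1,m_2) = (5;3,2).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
If all $m_D$ equal $1$, then all $b_D$ equal $1$ by tameness, and (1) follows from Theorem \ref{thm:congruence}. From now on we assume that some $m_D$ is greater than $1$.

Let $H = f^*\cO(1)$. The group $\Pic(X)$ is finitely generated and torsion-free, as $X$ is simply-connected. Each $G_D$ is a rational multiple of $H$, so the vertical line bundles form an infinite cyclic group. Choose its generator $L$ so that $H = L^m$ with $m \ge 1$. If $m$ were $1$, then each effective divisor $G_D$ would be the pullback of a divisor on $\P^n$, which is impossible when $m_D>1$. Thus $m>1$. Write
\[
\cO_X(P) = L^{-a}, \qquad a \in \Z.
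\]
Put $\varphi(j) = \chi(\P^n, f_*L^j)$. By Theorem \ref{thm:direct-images} and the Leray spectral sequence,
\begin{equation}\label{eq:chi}
\chi(X,L^j) = \sum_{i=0}^k \varphi(j-ia) \qquad \text{for all } j \in \Z.
\end{equation}
The left-hand side is a polynomial in $j$.

Let us show that $n=1$. The function $\delta(j) = j/m - \deg f_*L^j$ is periodic modulo $m$ by the projection formula. It is not constant, since $\delta(0)=0$ and $\delta(1) \notin \Z$. Hence some $m$-th root of unity $\zeta \ne 1$ occurs with a nonzero coefficient in the Fourier expansion of $\delta$. With $Q(x) = \binom{x+n}{n}$, Taylor's formula gives
\[
\varphi(j) = Q\big( j/m - \delta(j) \big) = \sum_{r=0}^n \frac{(-\delta(j))^r}{r!}\, Q^{(r)}(j/m).
\]
We can therefore write $\varphi(j) = \sum_{\eta^m=1} \eta^j \varphi_\eta(j)$ with polynomials $\varphi_\eta$, and such an expression is unique. The term $r=0$ contributes only to $\varphi_1$, and the terms $r \ge 2$ have degree at most $n-2$. It follows that $\varphi_\zeta$ has degree exactly $n-1$.

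Put $\xi = \zeta^{-a}$. Taking the coefficient of $\zeta^j$ in \eqref{eq:chi}, we obtain an identity of polynomials
\[
\sum_{i=0}^k \xi^i\, \varphi_\zeta(j-ia) = 0.
\]
Its coefficient of $j^{n-1}$ gives $\sum_{i=0}^k \xi^i = 0$. In particular $\xi \ne 1$, so $a \ne 0$. If $n \ge 2$, the coefficient of $j^{n-2}$ then gives $\sum_{i=0}^k i\,\xi^i = 0$. Thus $\xi$ would be a double root of $1+x+\dots+x^k$, which has only simple roots. We conclude that $n=1$.

Let $m_1,\dots,m_s$ be the multiplicities of the multiple fibers. Since the fibers are connected, $\pi_1(X)$ surjects onto the orbifold fundamental group
\[
\langle \gamma_1,\dots,\gamma_s \mid \gamma_1^{m_1} = \dots = \gamma_s^{m_s} = \gamma_1\cdots\gamma_s = 1 \rangle.
\]
This group is nontrivial for $s \ge 3$, and it is cyclic of order $\gcd(m_1,m_2)$ for $s=2$. Adding a smooth fiber if $s=1$, we are left with two fibers $m_1G_1$ and $m_2G_2$, where $m_1 > m_2 \ge 1$ are coprime. Then
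\[
m = m_1m_2, \qquad \cO_X(G_1) = L^{m_2}, \qquad \cO_X(G_2) = L^{m_1}.
\]
By \eqref{eq:P} and \eqref{eq:KB},
\[
kP = f^*K_{\P^1} + (m_1-1)G_1 + (m_2-1)G_2 \sim -G_1-G_2,
\]
so $ka = m_1+m_2$.

On the other hand $\chi(\cO_X)=0$, because $X$ is K-trivial of odd dimension. Hence $\chi(X,H^l) = l\,\chi(\cO_F) = l(k+1)$ for all $l$. As $\chi(X,L^j)$ is a polynomial in $j$, it follows that $\chi(X,L) = (k+1)/m$. We have shown that
\begin{equation}\label{eq:divisibility}
k \mid m_1+m_2 \qquad \text{and} \qquad m_1m_2 \mid k+1.
\end{equation}

These conditions give $m_1m_2 \le m_1+m_2+1$, that is, $(m_1-1)(m_2-1) \le 2$. If $m_2 \ge 2$, then $(m_1,m_2)=(3,2)$ and $k=5$. If $m_2=1$, then $k-1 \le m_1 \le k+1$, and $m_1 \ne k$ since $k \ge 2$. For $m_1 = k+1$ we get $k \mid 2$, so $(k;m_1)=(2;3)$. For $m_1=k-1$ we get $m_1 \mid 2$, so $(k;m_1)=(3;2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:divisor}]
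Let $F \subset X$ be a hyper-K\"ahler divisor of dimension $2k \ge 4$. It is well known that $F$ moves in a pencil; see for example \cite[\S 3]{BDF}. Indeed, $\cO_F(F) \simeq \cO_F$ by adjunction and $\rH^1(X,\cO_X)=0$, so $|F|$ is a base-point-free pencil. It defines a fibration $X \to \P^1$ having $F$ as a smooth fiber. This fibration is tame by Lemma \ref{lem:tame}(iii), and Theorem \ref{thm:Pn} gives $k \in \{2,3,5\}$.
\end{proof}

\subsection{Arbitrary pencils}

The first divisibility in \eqref{eq:divisibility} has an analog without tameness. To prove it we need the terminal lemma of Morrison and Stevens \cite{MorrisonStevens} in the following form, where $\{x\}$ denotes the fractional part of $x$.

\begin{lemma}[{\cite[(5.4)]{Reid}}]\label{lem:terminal}
Let $c_1,\dots,c_{2r}$ be integers prime to $k$ such that $\sum_\nu \{ic_\nu/k\} = r$ for all $0<i<k$. Then the $c_\nu$ can be divided into $r$ pairs, each with sum divisible by $k$.
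\end{lemma}

\begin{proposition}\label{prop:pencil}
In Assumption \ref{as:main}, suppose that $X$ is a Calabi--Yau manifold, that $B = \P^1$, and that $k \ge 3$. Then there are two distinct points $p_1,p_2 \in \P^1$ such that
\[
b_{p_1} + b_{p_2} = 0, \qquad b_p = 1 \quad \text{for } p \ne p_1,p_2.
\]
In particular, $k$ is at most the sum of the least multiplicities of the fibers over $p_1$ and $p_2$.
\end{proposition}

\begin{proof}
Put $u_p = w_p+1$. These integers are prime to $k$, almost all of them equal $1$, and $\sum_p (u_p-1) = -2$. For $0<i<k$ put
\[
S_i = \sum_p \lfloor iu_p/k \rfloor.
\]

Suppose that $S_i \le -2$. Then there is a nonzero rational one-form $\gamma$ on $\P^1$ with $\ord_p \gamma \ge \lfloor iu_p/k \rfloor$ for all $p$. Let $E$ be a component over $p$, of multiplicity $b$. By \eqref{eq:pole}, the order of $\sigma^i \wedge f^*\gamma$ along $E$ is at least
\[
b(\ord_p\gamma+1) - 1 - i\,p_E > \frac{b\,iu_p}{k} - 1 - \frac{i(bu_p-1)}{k} > -1.
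\]
So this is a nonzero holomorphic form of degree $2i+1 < \dim X$ on a Calabi--Yau manifold, a contradiction. Hence $S_i \ge -1$ for all $0<i<k$.

As $iu_p/k$ is never an integer, we have $S_i + S_{k-i} = \sum_p(u_p-1) = -2$. Therefore $S_i=-1$ for all $0<i<k$. Choose $s \ge 2$ points which include all those with $u_p \ne 1$, and let $u_1,\dots,u_s$ be the corresponding integers. Their sum is $s-2$, so the equality $S_i=-1$ reads
\[
\sum_{\nu=1}^s \{iu_\nu/k\} + (s-2)\{-i/k\} = s-1.
\]
Apply Lemma \ref{lem:terminal} to $u_1,\dots,u_s$ together with $s-2$ copies of $-1$. Since $k \ge 3$, two copies of $-1$ cannot form a pair. Thus $s-2$ of the $u_\nu$ are congruent to $1$, and the remaining two are opposite modulo $k$. The same then holds for their inverses $b_p$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Relative Hilbert schemes}

The following construction is elementary and may be known to experts. It stops at $k=3$, because the Hilbert scheme of four points on a threefold is singular.

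\begin{proposition}\label{prop:examples}
Let $k \in \{2,3\}$, and let $B$ be a Fano manifold with $\omega_B \simeq A^{-k}$ for a globally generated line bundle $A$. Then there is a Calabi--Yau manifold $X$ with a fibration $f\colon X \to B$ whose general fiber is the Hilbert scheme of $k$ points on a quartic K3 surface. There is a reduced component over every prime divisor of $B$.
\end{proposition}

Let $Z$ be the Hilbert scheme of $k$ points on $\P^3$. For $k \le 3$ it is smooth and irreducible of dimension $3k$; see for example \cite{Cheah}. Let $\cE$ be the rank $k$ vector bundle on $Z$ with fiber $\rH^0(\xi,\cO_\xi(4))$ at a subscheme $\xi$. It is generated by the space $W$ of quartic forms.

\begin{lemma}\label{lem:KZ}
The line bundle $\omega_Z \otimes \det\cE$ is trivial.
\end{lemma}

\begin{proof}
Let $Y$ be the blow-up of the diagonals in the open subset of $(\P^3)^k$ where no three points coincide, and let $R$ be its exceptional divisor. The natural map $q\colon Y \to Z$ is the quotient by the symmetric group onto an open set whose complement has codimension at least two. It is simply ramified along $R$.

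Let $N$ be the pullback to $Y$ of $\cO(4,\dots,4)$. The diagonals have codimension three, so $\omega_Y \simeq N^{-1}(2R)$ and $q^*\omega_Z \simeq N^{-1}(R)$. Evaluation at the $k$ points embeds $q^*\cE$ into the sum of the $k$ pullbacks of $\cO(4)$, and the cokernel is a line bundle on $R$. Thus $q^*\det\cE \simeq N(-R)$.

It follows that $\omega_Z \otimes \det\cE$ is torsion. Since $Z$ is unirational, it is simply-connected, and its Picard group has no torsion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:examples}]
A general element of $W \otimes \rH^0(B,A)$ defines a family of quartics $S_u \subset \P^3$, $u \in B$. It also defines a section of $\cE \boxtimes A$ on $Z \times B$, and we let $X$ be the zero locus of this section. Such sections generate the bundle, so $X$ is smooth of pure dimension $2k+n$, where $n = \dim B$. By adjunction and Lemma \ref{lem:KZ},
\[
\omega_X \simeq \big( (\omega_Z \otimes \det\cE) \boxtimes (\omega_B \otimes A^k) \big)\big|_X \simeq \cO_X.
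\]

The fiber of the projection $f\colon X \to B$ over $u$ is the Hilbert scheme $S_u^{[k]}$, where $S_u = \P^3$ if the quartic form vanishes. It is connected because $S_u$ is connected \cite[Proposition 2.3]{Fogarty}. Hence $X$ is connected and $f$ is a fibration. Its general fiber is hyper-K\"ahler \cite{Beauville}.

The quartic forms with a repeated factor, together with zero, form a cone of codimension at least two in $W$. As our family is general, $S_u$ is a reduced surface for $u$ outside a subset of codimension two. For such $u$, the morphism $f$ is smooth at every subscheme consisting of $k$ distinct smooth points of $S_u$. Thus there is a reduced component over every prime divisor. By \cite[Lemma 1.5]{Nori}, the sequence $\pi_1(F) \to \pi_1(X) \to \pi_1(B)$ is then exact, and $X$ is simply-connected.

Finally, $f$ is tame and all $m_D$ equal $1$, so $kP \sim f^*K_B$. As $\Pic(X)$ is torsion-free, we get $\cO_X(P) \simeq f^*A^{-1}$. Theorem \ref{thm:direct-images} gives $\rR^{2i}f_*\cO_X \simeq A^{-i}$. For $0<i<k$ the line bundle $A^{-i} \simeq \omega_B \otimes A^{k-i}$ has no cohomology, by Kodaira vanishing. The bundles $\cO_B$ and $\omega_B$ have cohomology only in degrees $0$ and $n$, respectively. By the Leray spectral sequence, $\rH^i(X,\cO_X)=0$ for $0<i<2k+n$.
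\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence-intro}]
For existence, apply Proposition \ref{prop:examples} to $B=\P^n$ and $A = \cO((n+1)/k)$. Conversely, if $k=2$ then all $b_D$ equal $1$ in $\Z/2$, so $n+1$ is even by Theorem \ref{thm:congruence}.
\end{proof}

\subsection{Multiple fibers}

The exceptional cases of Theorem \ref{thm:Pn} cannot be excluded by looking at one fiber at a time.

\begin{example}\label{ex:Enriques}
Let $g$ be an automorphism of order $m$ of a hyper-K\"ahler manifold $F$ of dimension $2k$, and assume that the group generated by $g$ acts freely. Then $m$ divides $k+1$, and $g$ multiplies the symplectic form by a primitive $m$-th root of unity $\zeta$. The quotient is an Enriques manifold of index $m$. Such manifolds exist for $(k,m) = (2,3)$, $(3,2)$, $(5,2)$ and $(5,3)$; see \cite{OguisoSchroer, BNWS}.

Let $g$ act on the unit disc $\Delta$ by $s \mapsto \zeta s$. The form $\sigma^k \wedge ds$ on $F \times \Delta$ is invariant. Hence $(F \times \Delta)/\langle g \rangle$ is a smooth K-trivial manifold, fibered over a disc with a central fiber of multiplicity $m$.
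\end{example}

The proof of Theorem \ref{thm:Pn} uses that the divisors $G_D$ are Cartier, and the theorem fails for canonical singularities.

\begin{example}
Let $S$ be a smooth quartic surface $x_0^4 = \psi(x_1,x_2,x_3)$. Multiplication of $x_0$ by $\sqrt{-1}$ induces an automorphism of $S^{[3]}$ which multiplies the symplectic form by $\sqrt{-1}$. Let $\Z/4$ act on $S^{[3]}$ in this way, and on the elliptic curve $C = \CC/\Z[\sqrt{-1}]$ by multiplication by $\sqrt{-1}$.

The diagonal action preserves the volume form, so $X = (S^{[3]} \times C)/(\Z/4)$ has canonical singularities and trivial canonical bundle. It is the quotient of $S^{[3]} \times \CC$ by a group generated by elements with fixed points, so it is simply-connected \cite{Armstrong}. The fibration $X \to C/(\Z/4) = \P^1$ has irreducible fibers. Three of them are multiple, with multiplicities $2$, $4$ and $4$.
\end{example}

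\begin{thebibliography}{BNWS11}

\bibitem[Arm68]{Armstrong}
M.~A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. \textbf{64} (1968), 299--301.

\bibitem[BDF+26]{BDF}
B.~Bakker, K.~DeVleming, S.~Filipazzi, R.~Laza, J.~Li, R.~Svaldi, C.~Wang and J.~Zhao, \emph{Deformations of fibered Calabi--Yau varieties}, arXiv:2604.14024.

\bibitem[Bea83]{Beauville}
A.~Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem[BDCS24]{BDCS}
C.~Birkar, G.~Di Cerbo and R.~Svaldi, \emph{Boundedness of elliptic Calabi--Yau varieties with a rational section}, J. Differential Geom. \textbf{128} (2024).

\bibitem[BNWS11]{BNWS}
S.~Boissi\`ere, M.~Nieper-Wi{\ss}kirchen and A.~Sarti, \emph{Higher dimensional Enriques varieties and automorphisms of generalized Kummer varieties}, J. Math. Pures Appl. \textbf{95} (2011), 553--563.

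\bibitem[BN16]{BorisovNuer}
L.~Borisov and H.~Nuer, \emph{On $(2,4)$ complete intersection threefolds that contain an Enriques surface}, Math. Z. \textbf{284} (2016), 853--876.

\bibitem[Cam04]{Campana}
F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier \textbf{54} (2004), 499--630.

\bibitem[Che98]{Cheah}
J.~Cheah, \emph{Cellular decompositions for nested Hilbert schemes of points}, Pacific J. Math. \textbf{183} (1998), 39--90.

\bibitem[CMSB02]{CMSB}
K.~Cho, Y.~Miyaoka and N.~I. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. \textbf{35} (2002), 1--88.

\bibitem[EFG+25]{EFGMS}
P.~Engel, S.~Filipazzi, F.~Greer, M.~Mauri and R.~Svaldi, \emph{Boundedness of some fibered K-trivial varieties}, arXiv:2507.00973.

\bibitem[Fog68]{Fogarty}
J.~Fogarty, \emph{Algebraic families on an algebraic surface}, Amer. J. Math. \textbf{90} (1968), 511--521.

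\bibitem[Fuj87]{Fujiki}
A.~Fujiki, \emph{On the de Rham cohomology group of a compact K\"ahler symplectic manifold}, Adv. Stud. Pure Math. \textbf{10} (1987), 105--165.

\bibitem[Jav26]{Javanpeykar}
A.~Javanpeykar, \emph{Calabi--Yau fibrations and orbifold Mordell}, arXiv:2611.27727.

\bibitem[KOS26]{KOS}
Y.-J. Kim, K.~Oguiso and E.~Shinder, \emph{Obstructions for codimension one multiple fibers of Lagrangian and Calabi--Yau fibrations}, arXiv:2608.10102.

\bibitem[Kol86a]{KollarI}
J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. \textbf{123} (1986), 11--42.

\bibitem[Kol86b]{KollarII}
J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves II}, Ann. of Math. \textbf{124} (1986), 171--202.

\bibitem[Kol96]{Kollar-curves}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KL09]{KollarLarsen}
J.~Koll\'ar and M.~Larsen, \emph{Quotients of Calabi--Yau varieties}, in: Algebra, arithmetic, and geometry, Vol.~II, Progr. Math. \textbf{270}, Birkh\"auser, 2009, 179--211.

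\bibitem[MS84]{MorrisonStevens}
D.~R. Morrison and G.~Stevens, \emph{Terminal quotient singularities in dimensions three and four}, Proc. Amer. Math. Soc. \textbf{90} (1984), 15--20.

\bibitem[Nor83]{Nori}
M.~V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 305--344.

\bibitem[OS11]{OguisoSchroer}
K.~Oguiso and S.~Schr\"oer, \emph{Enriques manifolds}, J. Reine Angew. Math. \textbf{661} (2011), 215--235.

\bibitem[Rei87]{Reid}
M.~Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. \textbf{46}, Part 1 (1987), 345--414.

\bibitem[ZZ05]{ZhangZuo}
Y.~Zhang and K.~Zuo, \emph{Calabi--Yau varieties with fibre structures}, arXiv:math/0504141.

\end{thebibliography}

\end{document}
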